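\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Hypothesis}[Lemma]{Hypothesis}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title[Steady Boltzmann flow past a cylinder]{Steady Flow past an Obstacle for the 2-d Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

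\begin{abstract}
We study the steady flow of a hard sphere gas past an infinite cylinder with convex cross section and a diffusely reflecting wall. For every small speed $\lambda>0$ we prove that the Boltzmann equation has a nonnegative, locally unique solution that converges at infinity to the Maxwellian moving with this speed. This is the plane counterpart of the theorem of Ukai and Asano in dimensions three and higher. We also show that, when the wall has the temperature of the incoming gas, the drag is $4\pi\eta\lambda/(\ln(1/\lambda)+b+\rmo(1))$, where $\eta$ is the viscosity. Lamb's law therefore holds at every Knudsen number, and the size and shape of the obstacle enter only through the constant $b$.

There are two difficulties. Because of the Stokes paradox, the linearization about the gas at rest has no solution with the required limit. In addition, the wake decays so slowly that the collision term is critical. We treat the first by extracting the Oseen operator from the symbol of the nonlocal linearization and adding its logarithmic amplitude as an unknown in a Fredholm equation on the wall. Matching then produces the small factor $1/\ln(1/\lambda)$, which allows us to treat the second by a contraction in a weak Lebesgue space.
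\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The Boltzmann equation describes a dilute gas through the density $F(x,v)$ of molecules with position $x$ and velocity $v$. In a steady state, free transport balances binary collisions,
\begin{equation}\label{e:boltz}
v\cdot\nabla_x F=Q(F,F).
\end{equation}
It is the basic model for flows around bodies whose size is comparable to the mean free path, such as thin wires and the fibers of aerosol filters \cite{CIP}.

In this paper the body is an infinite cylinder with cross section $\Ob\subset\R^2$. Thus $x\in\Omega=\R^2\setminus\overline{\Ob}$ and $v\in\R^3$. We write $\bar v=(v_1,v_2)$, and we regard plane vectors as vectors in $\R^3$ with zero third component. Let $n$ be the unit normal on $\partial\Omega$ that points into the gas, and let $\gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm v\cdot n>0\}$. The wall has temperature $T_w$ and reflects diffusely,
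\begin{equation}\label{e:bc}
F=M_w(v)\int_{v'\cdot n<0}F(x,v')\,|v'\cdot n|\,dv'\quad\text{on }\gamma_+,\qquad M_w=\frac{\rme^{-|v|^2/2T_w}}{2\pi T_w^2}.
\end{equation}
Far from the body the gas moves uniformly with speed $\lambda$,
\begin{equation}\label{e:infty}
F\to M=(2\pi)^{-3/2}\rme^{-|\zeta|^2/2}\quad\text{as }|x|\to\infty,\qquad \zeta=v-(\lambda,0,0).
\end{equation}

Ukai and Asano \cite{UA} solved the problem of slow flow past a convex obstacle in space dimensions three and higher. Their theory was extended in \cite{UYZ}, and Esposito, Guo and Marra \cite{EGM} derived the hydrodynamic limit in three dimensions. The plane is different. Cercignani \cite{Cer} showed that the Stokes paradox persists in kinetic theory, so the linearization about the gas at rest cannot be the starting point of a construction. For a viscous fluid the paradox was resolved formally by Lamb \cite{Lamb}. It was resolved rigorously by Finn and Smith \cite{FS}, and in the compressible case by Galdi, Novotn\'y and Padula \cite{GNP}. Uniqueness for the incompressible flow was proved by Korobkov and Ren \cite{KR}, and \cite{GKR} surveys the remaining questions. For a rarefied gas there are matched expansions and computations, for instance those of Yamamoto and Sera \cite{YS} for a relaxation model. To our knowledge the existence of solutions to \eqref{e:boltz}--\eqref{e:infty} in the plane has remained open, even for a disc and small $\lambda$.

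Our approach comes from the work of Jaramillo and Venkataramani \cite{JV} on target patterns in planar arrays of nonlocally coupled oscillators. They also face a nonlocal operator whose inverse grows logarithmically. They factor its symbol so as to expose the Laplacian, and they restore invertibility by adding the amplitude of the logarithm as an unknown. In the far field they keep a small wavenumber $\lambda$ inside the linear operator, and they relate $\lambda$ to the data by matching. We carry out this program for the linearized Boltzmann operator, with the Oseen operator in the role of the local model and the speed of the gas in the role of the wavenumber.

Several other ingredients have precedents. The observation that $1/\ln(1/\lambda)$ is the small parameter of the nonlinear problem is due to Finn and Smith. Low frequency expansions of the symbol go back to Ellis and Pinsky \cite{EP}, and Ukai and Asano combine them with an equation on the boundary. Splitting a logarithmic term of finite rank from a plane Green function is Simon's device \cite{Sim}. Our pointwise bounds follow the iteration of Vidav and Guo \cite{Vid,Guo}, and weak Lebesgue spaces were used for exterior flows in \cite{KY}.

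We make the following assumptions.

\begin{Hypothesis}\label{h:gas}
The molecules are hard spheres:
\[
Q(F,G)=\frac12\int_{\R^3}\int_{S^2}|(v-v_*)\cdot\sigma|\,\big(F'G_*'+G'F_*'-FG_*-GF_*\big)\,d\sigma\,dv_*,
\]
where $v'=v-((v-v_*)\cdot\sigma)\sigma$ and $v_*'=v+v_*-v'$.
\end{Hypothesis}

\begin{Hypothesis}\label{h:wall}
The set $\Ob$ is nonempty, open, bounded and convex, and the constant $T_w$ satisfies $|T_w-1|\le\lambda$.
\end{Hypothesis}

We need no smoothness of $\partial\Ob$. Since $\Ob$ can have any size, the Knudsen number is arbitrary. The main theorem uses the following {\bf notation}.
\begin{itemize}
\item We set $\ell=\ln(1/\lambda)$ and $F=M+\sqrt M f$, and we define
\[
Lf=-2M^{-1/2}Q(M,\sqrt Mf),\qquad \Gamma(f,g)=M^{-1/2}Q(\sqrt Mf,\sqrt Mg).
\]
\item The pairing in $L^2_v$ is $\langle\cdot,\cdot\rangle$. We put $\psi_j=\zeta_j\sqrt M$ for $j=1,2,3$ and $\psi_4=(|\zeta|^2-5)\sqrt{M/10}$. These functions are orthonormal. For $\Theta\in\R^4$ we write $\Theta\cdot\psi=\sum\Theta_j\psi_j$.
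\item The viscosity and the thermal diffusivity are the positive constants $\eta=\langle L^{-1}(\zeta_1\psi_2),\zeta_1\psi_2\rangle$ and $\kappa=\langle L^{-1}(\zeta_1\psi_4),\zeta_1\psi_4\rangle$. They do not depend on $\lambda$.
\item With $\jv=(1+|v|^2)^{1/2}$, let $H=L^2(\jv dv)$ and $H'=L^2(\jv^{-1}dv)$. The symbols $L^pH$ and $L^{p,\infty}H$ denote the Lebesgue and weak Lebesgue spaces of $H$-valued functions of $x$. The space $L^\infty_\beta$ has the norm $\operatorname{ess\,sup}\jv^\beta|f|$.
\item The space $X$ has the norm $\|f\|_X=\|f\|_*+\lambda^{-3/4}\|f\|_{L^\infty_3}$, where
\[
\|f\|_*=\lambda^{-1/3}\|f\|_{L^{3,\infty}H}+\lambda^{-1/2}\|f\|_{L^4H}.
\]
\item The force on the body and the energy it gives to the gas, per unit length, are
\[
D=-\int_{\partial\Omega}\int v\,(v\cdot n)F\,dv\,dS,\qquad q=\int_{\partial\Omega}\int\tfrac12|v|^2(v\cdot n)F\,dv\,dS.
\]
\end{itemize}
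Equations are understood in the sense of distributions, and boundary values are traces along characteristics. Finally, let
\[
J=\operatorname{diag}\Big(\frac1{4\pi\eta},\frac1{4\pi\eta},\frac1{2\pi\eta},\frac1{2\pi\kappa}\Big),\qquad \Theta^0=\big(-\lambda,\,0,\,0,\,\sqrt{5/2}\,(T_w-1)\big).
\]

\begin{Theorem}\label{t:main}
Assume Hypotheses \ref{h:gas} and \ref{h:wall}. There are constants $\lambda_0,\delta_0,C>0$ and a real $4\times4$ matrix $\Lambda$, all depending only on $\Ob$, with the following property. For $0<\lambda<\lambda_0$ the problem \eqref{e:boltz}, \eqref{e:bc} has exactly one solution $F=M+\sqrt Mf$ with $\|f\|_X\le\delta_0$. Moreover:
\begin{enumerate}
\item $F\ge0$, $\|f\|_{L^\infty_3}\le C\lambda$ and $\|f\|_X\le C/\ell$. Condition \eqref{e:infty} holds in the sense that $\|1_{|x|>R}f\|_{L^\infty_3}\to0$ as $R\to\infty$.
\item The vector $m=\big(-D,\sqrt{2/5}\,(q+\lambda D_1)\big)\in\R^4$ satisfies, as $\lambda\to0$,
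\begin{equation}\label{e:law}
m=(\ell J+\Lambda)^{-1}\Theta^0+\rmo(\lambda\ell^{-2}).
\end{equation}
In particular,
\[
D=\frac{4\pi\eta\lambda}{\ell}(1,0,0)+\rmO(\lambda\ell^{-2}),\qquad q=\frac{5\pi\kappa(T_w-1)}{\ell}+\rmO(\lambda\ell^{-2}).
\]
\item The Oseen field $\cU[m]$ defined in \eqref{e:oseen} satisfies $\|f-\cU[m]\|_*\le C\ell^{-2}$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
If $T_w=1$, then \eqref{e:law} gives Lamb's law with $b=4\pi\eta\Lambda_{11}$:
\[
D_1=\frac{4\pi\eta\lambda}{\ln(1/\lambda)+b+\rmo(1)}.
\]
In terms of the resistance $\varepsilon=D_1/\lambda$ this reads $\lambda=\rme^{b+\rmo(1)}\exp(-4\pi\eta/\varepsilon)$, which is the analogue of the exponentially small wavenumber in \cite{JV}. By scaling, $\|\cU[m]\|_*$ is of exact order $1/\ell$. Part (3) therefore identifies the leading term of $f$.
\end{Remark}

Section \ref{s:formal} derives \eqref{e:law} to leading order by a formal matching. Section \ref{s:spaces} collects properties of the function spaces and of the transport operator. Section \ref{s:main} treats the linear problem, first for $\lambda=0$ and then for $\lambda>0$, and proves Theorem \ref{t:main}. Two lemmas from Section \ref{s:spaces} are proved in Appendix \ref{s:app}.

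\section{Matched asymptotics for 2D flow past an obstacle}\label{s:formal}

We first rewrite the problem. Using traces from the side of the gas, set
\[
\cB f=f|_{\gamma_+}-\frac{M_w}{\sqrt M}\int_{v'\cdot n<0}(f\sqrt M)(x,v')\,|v'\cdot n|\,dv'.
\]
Then \eqref{e:boltz} and \eqref{e:bc} become
\begin{equation}\label{e:f}
v\cdot\nabla f+Lf=\Gamma(f,f)\quad\text{in }\Omega,\qquad \cB f=r_*:=-\cB\sqrt M.
\end{equation}
The Maxwellian $\tilde M$ at rest with temperature $T_w$ and density $1/T_w$ satisfies \eqref{e:bc}. Hence $r_*=\cB((\tilde M-M)/\sqrt M)$. Since
\[
\ln(\tilde M/M)=-\lambda\zeta_1+\tfrac12(T_w-1)(|\zeta|^2-5)+\rmO(\lambda^2\jv^2),
\]
we obtain
\begin{equation}\label{e:data}
r_*=\cB(\Theta^0\cdot\psi)+\rmO(\lambda^2)\quad\text{in }L^\infty_3.
\end{equation}

We next define the far field. For $\xi=|\xi|\omega\in\R^2\setminus\{0\}$ let $\cE(\xi)$ be the operator that vanishes on functions orthogonal to $\psi_1,\dots,\psi_4$ and acts on their span by the block diagonal matrix
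\begin{equation}\label{e:E}
\cE(\xi)=\operatorname{diag}\Big(\frac{\omega^\perp\otimes\omega^\perp}{\rmi\lambda\xi_1+\eta|\xi|^2},\ \frac1{\rmi\lambda\xi_1+\eta|\xi|^2},\ \frac1{\rmi\lambda\xi_1+\kappa|\xi|^2}\Big).
\end{equation}
With $\hat h(\xi)=\int\rme^{-\rmi x\cdot\xi}h\,dx$, the Oseen field with source $m\in\R^4$ is given by
\begin{equation}\label{e:oseen}
\widehat{\cU[m]}(\xi)=\cE(\xi)(m\cdot\psi).
\end{equation}
Its first two components are the velocity of Oseen's fundamental solution. Its thermal component is $\frac{m_4}{2\pi\kappa}\rme^{\lambda x_1/2\kappa}\mathsf K_0(\lambda|x|/2\kappa)$, where $\mathsf K_0$ is the modified Bessel function.

The rest of this section is heuristic and is not used in the proofs. By \eqref{e:data}, a regular expansion in $\lambda$ starts with $f\approx\Theta^0\cdot\psi$, which does not vanish at infinity. To correct this we add a solution of the linearized problem that carries a flux $m$ of momentum and energy. Many mean free paths from the wall it obeys the Stokes and Laplace equations, so the {\it inner} expansion is
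\[
f\approx\big(\Theta^0-Jm\ln|x|+\rmO(|m|)\big)\cdot\psi .
\]
This expansion fails at $|x|\sim1/\lambda$, where convection is as strong as diffusion. There we use the {\it outer} solution $\cU[m]$. For $\lambda|x|\ll1$ it behaves like
\[
\big(Jm\,(\ell-\ln|x|)+\rmO(|m|)\big)\cdot\psi .
\]
The two agree in the intermediate region $1\ll|x|\ll1/\lambda$ when $\ell Jm=\Theta^0+\rmO(|m|)$. The outer solution thus has size $\lambda/\ell$ on the scale $1/\lambda$, and its effective Reynolds number is $1/\ell$. In the wake it decays like $x_1^{-1/2}$ across a width $x_1^{1/2}$. It therefore lies in $L^{3,\infty}$ but not in $L^3$, which explains the choice of $X$.

\section{Weighted Spaces}\label{s:spaces}

From now on $0\le\lambda\le1/2$, and $\lambda$ is taken smaller when needed. The constants $c,C>0$ depend only on $\Ob$. All limits as $\lambda\to0$ are uniform in $T_w$. We attach a subscript $\lambda$ to an operator only when the dependence matters.

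We use the following classical facts; see \cite{Grad}, \cite[Chapter 7]{CIP}, and \cite{GPS} for the first bound in (K3). They are usually stated for $\lambda=0$, and they carry over by translation in $v$. A superscript $+$ on $Q$ or $\Gamma$ denotes the gain term.
\begin{enumerate}
\item[(K1)] $L=\nu-K$, where $\nu(v)$ is Lipschitz and $c\jv\le\nu\le C\jv$. Moreover $K=K^+-K^-$, where $K^+f=2M^{-1/2}Q^+(M,\sqrt Mf)$. The operators $K^\pm$ are compact and self-adjoint on $L^2_v$ and have nonnegative kernels. The operator $|K|=K^++K^-$ maps $L^p_v$ to $L^\infty_v$ for $2\le p\le\infty$, and $L^\infty_\beta$ to $L^\infty_{\beta+1}$ for $\beta\ge0$.
\item[(K2)] The kernel of $L$ is $N=\operatorname{span}\{\sqrt M,\psi_1,\dots,\psi_4\}$. If $P$ is the orthogonal projection of $L^2_v$ onto $N$ and $P^\perp=I-P$, then $\langle Lf,f\rangle\ge c\|P^\perp f\|_H^2$.
\item[(K3)] $P\Gamma=0$, $\|\Gamma(f,g)\|_{H'}\le C\|f\|_H\|g\|_H$, and $\|\Gamma(f,g)\|_{L^\infty_2}\le C\|f\|_{L^\infty_3}\|g\|_{L^\infty_3}$. The last bound also holds for $\Gamma^+$.
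\end{enumerate}
Since $\nu$ is Lipschitz and $K$ is compact, $K_\lambda\to K_0$ and $L_\lambda-L_0\to0$ in the operator norm of $L^2_v$. The operators $L$ and $v_j$ are bounded from $H$ to $H'$.

For $\lambda>0$ let $Y$ be the space of functions $g$ on $\Omega\times\R^3$ with $Pg=0$ and finite norm
\[
\|g\|_Y=\lambda^{-2/3}\|g\|_{L^{3/2,\infty}H'}+\lambda^{-1}\|g\|_{L^2H'}+\lambda^{-3/2}\|g\|_{L^\infty_2}.
\]
We extend such functions by zero to $\Ob$. By (K3) and H\"older's inequality,
\begin{equation}\label{e:bilinear}
\|\Gamma(f,\tilde f)\|_Y\le C\|f\|_X\|\tilde f\|_X .
\end{equation}
For functions with values in a Hilbert space, the Fourier transform maps $L^p$ to $L^{p'}$ for $1\le p\le2$. By real interpolation it also maps $L^{3/2,\infty}$ to $L^{3,\infty}$. On the Fourier side we use the weight $\rho(\xi)=\lambda|\xi_1|+|\xi|^2$.

\begin{Lemma}\label{l:rho}
For $\lambda>0$,
\[
\|\rho^{-1}\|_{L^{3/2,\infty}}\le C\lambda^{-2/3},\qquad \|\rho^{-1}\|_{L^{4/3}}\le C\lambda^{-1/2},\qquad \|\rho^{-1}\|_{L^1(|\xi|\le1)}\le C\ell .
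\]
\end{Lemma}

\begin{proof}
The set $\{\rho<s\}$ has area at most $4\min(s,s^{3/2}/\lambda)$. This gives the first bound. The other two follow by integrating the distribution function separately over $s<\lambda^2$ and $s>\lambda^2$.
\end{proof}

\subsection{Fredholm properties of the transport operator}

Let $T=v\cdot\nabla+\nu$. On the whole plane its inverse is
\[
T^{-1}h(x,v)=\int_0^\infty\rme^{-\nu s}h(x-s\bar v,v)\,ds .
\]
It is bounded from $L^2H'$ to $L^2H$ and from $L^\infty_\beta$ to $L^\infty_{\beta+1}$. A solution of $TU=h$ with $U$ and $h$ in $L^2(\langle x\rangle^{-3}dx;H')$ equals $T^{-1}h$, since nonzero solutions of the homogeneous equation grow exponentially along backward rays.

We equip $\gamma_\pm$ with the measure $|v\cdot n|\,dS\,dv$. For $\phi\in L^2(\gamma_+)$ we define the {\it emitted field} by
\[
\cS\phi(x+s\bar v,v)=\rme^{-\nu s}\phi(x,v),\qquad (x,v)\in\gamma_+,\quad s>0,
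\]
and we set $\cS\phi=0$ at all other points. By convexity, for fixed $v$ these rays are disjoint and never return to $\overline\Ob$. Hence $\cS\phi$ vanishes in $\Ob$ and on $\gamma_-$, and
\begin{equation}\label{e:S}
\cB\cS\phi=\phi,\qquad T\cS\phi=\phi\,(v\cdot n)_+\,\delta_{\partial\Omega}\quad\text{in }\R^2 .
\end{equation}
Fix a disc $B\supset\overline\Ob$. For a small constant $a>0$ let $E=L^2(\rme^{2a|x|}dx;L^2_v)$.

\begin{Lemma}\label{l:transport}
\begin{enumerate}
\item $\|U\|_{L^2(\gamma_\pm)}\le C\big(\|U\|_{L^2(B;H)}+\|v\cdot\nabla U\|_{L^2(B;H')}\big)$ whenever the right side is finite. For such $U$ the traces from the two sides of the wall agree.
\item $\cS$ is bounded from $L^2(\gamma_+)$ to $L^2H$. The operator $K\cS:L^2(\gamma_+)\to E$ is compact, and it converges in norm to $K_0\cS_0$ as $\lambda\to0$.
\item For any data in $L^2(\gamma_-)$, the equation $v\cdot\nabla f+Lf=0$ in $\Ob$ has a solution $f\in L^2(\Ob;H)$ with these values on $\gamma_-$. Its trace on $\gamma_+$ lies in $L^2(\gamma_+)$.
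\end{enumerate}
\end{Lemma}

The next lemma turns integral bounds into pointwise ones. Let $\cA=T^{-1}|K|$ and $Z_0=L^2_{x,v}+L^\infty_xL^2_v$.

\begin{Lemma}\label{l:sup}
\begin{enumerate}
\item $\cA$ is bounded on $L^\infty_3$, and $\cA^3$ is bounded from $L^4_xL^2_v$ to $L^\infty_3$.
\item Suppose that $f\in Z_0$ satisfies $f=\cS\phi+T^{-1}(Kf+g)$ in $\R^2$ and $\cB f=r$. Then
\[
\|f\|_{L^\infty_3}\le C\big(\|f\|_{Z_0}+\|g\|_{L^\infty_2}+\|r\|_{L^\infty_3}\big).
\]
\end{enumerate}
\end{Lemma}

\section{The Exterior Boltzmann Equation}\label{s:main}

We fill the obstacle with a fictitious gas and place an unknown source $\phi$ on $\gamma_+$. The equation can then be inverted on the whole plane, and the boundary condition becomes an equation for $\phi$. Section \ref{s:nonlocal} studies the inverse on the whole plane. Section \ref{s:inter} solves the equation for $\phi$ at $\lambda=0$, and Section \ref{s:full} constructs the solution for $\lambda>0$. The matching is done in Section \ref{s:match}.

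\subsection{Nonlocal Operators}\label{s:nonlocal}

The symbol of $v\cdot\nabla+L$ is $A(\xi)=\rmi v\cdot\xi+L:H\to H'$. The following proposition shows that the nonintegrable part of its inverse at $\lambda=0$ is the Oseen symbol \eqref{e:E}, and that this description is uniform in $\lambda$.

\begin{Proposition}\label{p:symbol}
For $\xi\ne0$ the operator $A(\xi)$ has an inverse $R(\xi):H'\to H$ that depends smoothly on $\xi$. There is $r_0\in(0,1)$ such that $\|R(\xi)\|\le C$ for $|\xi|\ge r_0$, and
\begin{equation}\label{e:symbol}
\|R(\xi)-\cE(\xi)\|\le C|\xi|^{-1},\qquad \|R(\xi)P^\perp\|\le C\rho^{-1/2}\qquad\text{for }0<|\xi|\le r_0 .
\end{equation}
Also $\|\cE(\xi)\|\le C/\rho$ for all $\xi\neq0$. As $\lambda\to0$, $R_\lambda(\xi)\to R_0(\xi)$ in norm for each $\xi\ne0$, uniformly on $|\xi|\ge r_0$.
\end{Proposition}

\begin{proof}
The operator $A(\xi)$ is a compact perturbation of the isomorphism $\nu+\rmi v\cdot\xi$. If $A(\xi)f=0$, then $f\in N$ by (K2). Hence $(v\cdot\xi)f=0$ and $f=0$. So $A(\xi)$ is invertible, and its inverse is smooth because $A$ is affine in $\xi$.

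Fix any $r_0>0$. Suppose that $\|f_j\|_H=1$, $|\xi_j|\ge r_0$ and $A_{\lambda_j}(\xi_j)f_j\to0$. By (K2), $P_{\lambda_j}^\perp f_j\to0$ in $H$. Therefore $(v\cdot\xi_j)f_j/|\xi_j|\to0$ in $H'$. Along a subsequence $f_j$ converges in $H$ to some $p\ne0$, and $(v\cdot\omega)p=0$ for a unit vector $\omega$. This is impossible, so $R$ is uniformly bounded on $|\xi|\ge r_0$.

Now let $\xi=|\xi|\omega$ be small, and recall that $v\cdot\xi=\lambda\xi_1+\zeta\cdot\xi$. We write $A$ in blocks with respect to $P$ and $P^\perp$. The block $P^\perp AP^\perp$ has the inverse $L^{-1}+\rmO(|\xi|)$, and the off-diagonal blocks are $\rmO(|\xi|)$. The Schur complement on $N$ is
\[
\Sigma=\rmi\lambda\xi_1+\rmi|\xi|A_\omega+|\xi|^2B_\omega+\rmO(|\xi|^3),
\]
where $A_\omega=P(\zeta\cdot\omega)P$ and $B_\omega=P(\zeta\cdot\omega)P^\perp L^{-1}P^\perp(\zeta\cdot\omega)P$. Block inversion gives
\begin{equation}\label{e:block}
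R=(P+\rmO(|\xi|))\,\Sigma^{-1}\,(P+\rmO(|\xi|))+\rmO(1).
\end{equation}

The kernel $N_0$ of the symmetric operator $A_\omega$ on $N$ has the orthonormal basis $(\zeta\cdot\omega^\perp)\sqrt M$, $\psi_3$, $\psi_4$. Its orthogonal complement $N_1$ is spanned by $(\zeta\cdot\omega)\sqrt M$ and $|\zeta|^2\sqrt M$, and there $A_\omega$ has the eigenvalues $\pm\sqrt{5/3}$. Since $L$ commutes with orthogonal transformations of $\zeta$, the compression of $B_\omega$ to $N_0$ is $\operatorname{diag}(\eta,\eta,\kappa)$.

Because $\lambda\le1/2$, the block of $\Sigma$ on $N_1$ has an inverse of size $\rmO(|\xi|^{-1})$. The blocks that couple $N_0$ and $N_1$ are $\rmO(|\xi|^2)$. The Schur complement of $\Sigma$ on $N_0$ is therefore
\[
\rmi\lambda\xi_1+|\xi|^2\operatorname{diag}(\eta,\eta,\kappa)+\rmO(|\xi|^3).
\]
Without the error term, its inverse is $\cE(\xi)$, which is $\rmO(1/\rho)$. With the error term, its inverse is $\cE+\rmO(|\xi|^3\rho^{-2})$ for $|\xi|\le r_0$, if $r_0$ is small. We have $|\xi|^2\le\rho\le2|\xi|$, so a second block inversion gives
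\[
\Sigma^{-1}=\cE+\rmO(|\xi|^{-1})=\rmO(1/\rho).
\]
Inserting this in \eqref{e:block} proves the first bound in \eqref{e:symbol}. It also gives $RP^\perp=\rmO(|\xi|/\rho)+\rmO(1)=\rmO(\rho^{-1/2})$. The last assertion follows from $R_\lambda-R_0=R_\lambda(L_0-L_\lambda)R_0$.
\end{proof}

For $\lambda>0$ define $G$ by $\widehat{Gh}=R\hat h$, for $h\in E$ or $h\in Y$. In both cases $R\hat h$ is integrable on $|\xi|\le r_0$ and square integrable on $|\xi|>r_0$. Hence $Gh\in L^\infty H+L^2H$, and $(v\cdot\nabla+L)Gh=h$ in $\R^2$. Since $R(-\xi)$ is the complex conjugate of $R(\xi)$, the operator $G$ preserves real functions.

We now separate the part of $G$ that diverges as $\lambda\to0$. For $h\in E$ let $m_j(h)=\int\langle h,\psi_j\rangle dx$. For $\lambda\ge0$ set
\[
G^\flat h(x)=\frac1{4\pi^2}\int\Big(\rme^{\rmi x\cdot\xi}R(\xi)\hat h(\xi)-1_{|\xi|\le r_0}\,\cE(\xi)\,(m(h)\cdot\psi)\Big)d\xi ,
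\]
where the integral over $|\xi|>r_0$ is taken in the $L^2$ sense.

\begin{Lemma}\label{l:split}
The function $G^\flat h$ solves $(v\cdot\nabla+L)G^\flat h=h$. For every disc $B'$, the operators $G^\flat_\lambda:E\to L^2(B';H)$ are bounded and converge in norm to $G^\flat_0$ as $\lambda\to0$. For $\lambda>0$,
\begin{equation}\label{e:split}
Gh=G^\flat h+(J_\lambda m(h))\cdot\psi,\qquad J_\lambda=\ell J+J'+\rmO(\lambda),
\end{equation}
where $J_\lambda$ and $J'$ are real matrices and $J'$ does not depend on $\lambda$.
\end{Lemma}

\begin{proof}
The function $\hat h$ is bounded and Lipschitz, with constants at most $C\|h\|_E$. Since $\cE\hat h(0)=\cE(m(h)\cdot\psi)$, Proposition \ref{p:symbol} gives
\begin{equation}\label{e:low}
\big\|R\hat h-\cE(m(h)\cdot\psi)\big\|_H\le C|\xi|^{-1}\|h\|_E\qquad\text{for }|\xi|\le r_0 .
\end{equation}
On this disc the integrand that defines $G^\flat h$ is thus bounded by $C(1+|x|)|\xi|^{-1}\|h\|_E$. Boundedness and convergence follow from dominated convergence on $|\xi|\le r_0$ and from Plancherel's theorem on $|\xi|>r_0$.

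The first identity in \eqref{e:split} holds with $J_\lambda=(2\pi)^{-2}\int_{|\xi|\le r_0}\cE\,d\xi$. For $d\in\{\eta,\kappa\}$,
\[
\int_0^{r_0}\frac{s\,ds}{\rmi\lambda s\omega_1+ds^2}=\frac1d\big(\ell+\ln(dr_0)-\ln(\rmi\omega_1)\big)+\rmO(\lambda).
\]
The function $\ln(\rmi\omega_1)$ is integrable on the circle, and $\omega^\perp\otimes\omega^\perp$ has mean $I/2$. This gives the expansion of $J_\lambda$. Finally, constant elements of $N$ solve the homogeneous equation. So $G^\flat h$ solves the same equation as $Gh$ when $\lambda>0$, and the case $\lambda=0$ follows in the limit.
\end{proof}

\subsection{Intermediate Approximation}\label{s:inter}

For $\phi\in L^2(\gamma_+)$ put
\[
m_j(\phi)=\int_{\gamma_+}\phi\,\psi_j\,(v\cdot n)\,dS\,dv .
\]
Since $K\psi_j=\nu\psi_j$ and $\int\nu\,\cS\phi\,dx=\int_{\partial\Omega}\phi\,(v\cdot n)_+dS$, we have $m(K\cS\phi)=m(\phi)$.

By \eqref{e:S}, the function $\cS\phi+GK\cS\phi$ solves the homogeneous equation away from the wall. According to \eqref{e:split}, it contains the constant $\Theta\cdot\psi$ with $\Theta=J_\lambda m(\phi)$, and this constant diverges as $\lambda\to0$ for a fixed $\phi$ with $m(\phi)\neq0$. We therefore treat $\Theta$ as an independent unknown. On $L^2(\gamma_+)\times\R^4$ define
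\[
\bM_\lambda(\phi,\Theta)=\Big(\phi+\cB G^\flat K\cS\phi+\cB(\Theta\cdot\psi),\ \ m(\phi)-J_\lambda^{-1}\Theta\Big),
\]
with the convention $J_0^{-1}=0$.

\begin{Proposition}\label{p:border}
The operator $\bM_0$ is invertible, and $\bM_\lambda\to\bM_0$ in norm. In particular, $\|\bM_\lambda^{-1}\|\le C$ for small $\lambda$.
\end{Proposition}

\begin{proof}
We have $v\cdot\nabla G^\flat h=h-LG^\flat h$. Lemma \ref{l:split} and Lemma \ref{l:transport}(1) then show that the traces of $G^\flat h$ are bounded operators on $E$ that converge in norm. The operator $\cB$, acting on traces, also converges in norm. By Lemma \ref{l:transport}(2), $\bM_\lambda\to\bM_0$, and $\bM_0$ is a compact perturbation of the identity. It remains to prove that $\bM_0$ is injective.

Let $\lambda=0$, so that $T_w=1$, and suppose that $\bM_0(\phi,\Theta)=0$. Set
\[
\tilde f=\cS\phi+G^\flat K\cS\phi,\qquad f=\tilde f+\Theta\cdot\psi .
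\]
Then $\cB f=0$ and $m(\phi)=0$. Both $f$ and $\tilde f$ solve
\begin{equation}\label{e:source}
v\cdot\nabla f+Lf=\phi\,(v\cdot n)_+\delta_{\partial\Omega}\quad\text{in }\R^2 .
\end{equation}
By \eqref{e:low}, the Fourier transform of $G^\flat K\cS\phi$ is $\rmO(|\xi|^{-1})$ near the origin, and hence lies in $L^{3/2}$ there. It follows that $\tilde f\in L^2H+L^3H$.

Let $\chi_R(x)=\chi(x/R)$, where $\chi\ge0$ is smooth, has compact support and equals $1$ near the origin. For large $R$, Green's formula in $\Omega$ gives
\[
\int_\Omega\chi_R\langle Lf,f\rangle dx+\tfrac12\big(\|f\|^2_{L^2(\gamma_-)}-\|f\|^2_{L^2(\gamma_+)}\big)=\tfrac12\int\nabla\chi_R\cdot\langle vf,f\rangle dx .
\]
The boundary term is nonnegative by $\cB f=0$ and the Cauchy--Schwarz inequality. On the right we insert $f=\tilde f+\Theta\cdot\psi$ and obtain three terms.
\begin{itemize}
\item The term that is quadratic in $\Theta$ vanishes, because $\int\nabla\chi_R\,dx=0$.
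\item The cross term equals $-\Theta\cdot m(\phi)=0$. To see this, test \eqref{e:source} for $\tilde f$ against $\chi_R\,\Theta\cdot\psi$.
\item The term that is quadratic in $\tilde f$ is at most $CR^{-1}\int_{|x|\le CR}\|\tilde f\|_H^2dx=\rmO(R^{-1/3})$.
\end{itemize}
Letting $R\to\infty$, we find that $Lf=0$ and $v\cdot\nabla f=0$ in $\Omega$.

Write $f=(\alpha_0(x)+\alpha(x)\cdot v+\alpha_4(x)|v|^2)\sqrt M$ in $\Omega$. Comparing powers of $v$ shows that $\alpha_0,\alpha_3,\alpha_4$ are constant and that $(\alpha_1,\alpha_2)$ is an infinitesimal rigid motion. So $\tilde f$ is affine in $x$ on $\Omega$. As it lies in $L^2H+L^3H$, it vanishes there. Now $\cB(\Theta\cdot\psi)=0$ says that the polynomial $\Theta\cdot\psi/\sqrt M$ is constant on a half space of velocities. Hence $\Theta=0$ and $f=0$ in $\Omega$.

In $\Ob$ the function $f$ solves the homogeneous equation and vanishes on $\gamma_-$, since it does not jump there. Green's formula in $\Ob$ shows that its interior trace on $\gamma_+$ vanishes as well. Since $\phi$ is the jump of $f$ on $\gamma_+$, we conclude that $\phi=0$.
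\end{proof}

\subsection{Full solution for fixed $\lambda$}\label{s:full}

Let $\lambda>0$ be small. We solve the linear problem
\begin{equation}\label{e:lin}
v\cdot\nabla f+Lf=g\quad\text{in }\Omega,\qquad \cB f=r,
\end{equation}
by the ansatz
\begin{equation}\label{e:ansatz}
f=\cS\phi+G(K\cS\phi+g),\qquad \bM_\lambda(\phi,\Theta)=(r-\cB Gg,\,0).
\end{equation}

\begin{Proposition}\label{p:linear}
Let $g\in Y$ and $r\in L^\infty_3(\gamma_+)$, and put $\cN=\|r\|_{L^\infty_3}+\lambda\ell^{1/2}\|g\|_Y$. Then \eqref{e:ansatz} is the only solution of \eqref{e:lin} in $X$. With $m=m(\phi)$, and with norms taken over $\R^2$,
\begin{align}
\|f\|_{L^\infty_3}&\le C\cN,\label{e:est1}\\
\|f-\cU[m]\|_*&\le C\big(\|g\|_Y+\lambda^{-1/2}\cN\big),\label{e:est2}\\
\|f\|_X&\le C\big(\|g\|_Y+(\lambda\ell)^{-1}\|r\|_{L^\infty_3}\big).\label{e:est3}
\end{align}
\end{Proposition}

\begin{proof}
{\it Step 1: the volume source.} Let $w$ be the part of $Gg$ with frequencies $|\xi|\le r_0$. Since $Pg=0$, \eqref{e:symbol} gives $\|\hat w\|_H\le C\rho^{-1/2}\|\hat g\|_{H'}$. Interpolation between $L^{3/2,\infty}$ and $L^2$ gives $\|g\|_{L^{8/5}H'}\le C\lambda^{3/4}\|g\|_Y$. By the Hausdorff--Young and H\"older inequalities and Lemma \ref{l:rho},
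\begin{align*}
\|w\|_{L^{3,\infty}H}&\le C\|\rho^{-1/2}\|_{L^{3,\infty}}\|g\|_{L^{3/2,\infty}H'}\le C\lambda^{1/3}\|g\|_Y,\\
\|w\|_{L^4H}&\le C\|\rho^{-1/2}\|_{L^{8/3}}\|g\|_{L^{8/5}H'}\le C\lambda^{1/2}\|g\|_Y,\\
\|w\|_{L^\infty H}&\le C\|\rho^{-1/2}\|_{L^2(|\xi|\le1)}\|g\|_{L^2H'}\le C\lambda\ell^{1/2}\|g\|_Y .
\end{align*}
Plancherel's theorem gives $\|Gg-w\|_{L^2H}\le C\lambda\|g\|_Y$. Hence, by Lemma \ref{l:transport}(1),
\begin{equation}\label{e:BG}
\|\cB Gg\|_{L^2(\gamma_+)}\le C\lambda\ell^{1/2}\|g\|_Y .
\end{equation}

{\it Step 2: the wall source.} Proposition \ref{p:border} and \eqref{e:BG} show that \eqref{e:ansatz} defines $(\phi,\Theta)$, with $\|\phi\|_{L^2(\gamma_+)}+|\Theta|\le C\cN$. The second component of the equation is $\Theta=J_\lambda m$. It yields the logarithmic gain
\begin{equation}\label{e:gain}
|m|\le C\cN/\ell .
\end{equation}
By \eqref{e:S} and \eqref{e:split}, the function $f$ solves \eqref{e:lin}.

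Let $w'$ be the part of $GK\cS\phi$ with $|\xi|\le r_0$. By \eqref{e:low},
\[
\widehat{w'}=\cE(m\cdot\psi)+\rmO(\cN/|\xi|)\quad\text{on }|\xi|\le r_0 .
\]
Together with \eqref{e:gain} and Lemma \ref{l:rho}, this gives $\|w'\|_{L^\infty H}\le C\cN$. The function $|\xi|^{-1}$ on $|\xi|\le r_0$, and the function $\rho^{-1}$ on $|\xi|>r_0$, are bounded in $L^{4/3}\cap L^{3/2}$. Therefore
\[
\|w'-\cU[m]\|_{L^3H}+\|w'-\cU[m]\|_{L^4H}\le C\cN .
\]
Lemma \ref{l:rho} also gives $\|\cU[m]\|_*\le C|m|/\lambda\le C\cN/(\lambda\ell)$.

{\it Step 3: the estimates.} The remainder $w''=f-w-w'$ consists of $\cS\phi$ and the high frequencies, so $\|w''\|_{L^2H}\le C\cN$. Thus $\|f\|_{Z_0}\le C\cN$. The function $U=f-\cS\phi$ solves $TU=Kf+g$, and hence $U=T^{-1}(Kf+g)$. Lemma \ref{l:sup}(2) now gives \eqref{e:est1}.

Since $L^\infty_3\subset L^\infty H$, it follows that $\|w''\|_{L^\infty H}\le C\cN$. By interpolation, $w''$ is $\rmO(\cN)$ in $L^3H$ and in $L^4H$. Adding the bounds for $w$, $w'$ and $w''$ proves \eqref{e:est2}. Estimate \eqref{e:est3} follows from \eqref{e:est1}, \eqref{e:est2} and the bound on $\cU[m]$, because $\lambda^{-3/4}\le C/(\lambda\ell)$.

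{\it Step 4: uniqueness.} Let $f\in X$ solve \eqref{e:lin} with $g=0$ and $r=0$. Its traces lie in $L^\infty_3\subset L^2(\gamma_\pm)$. Use Lemma \ref{l:transport}(3) to extend $f$ into $\Ob$ without a jump on $\gamma_-$. The extension solves \eqref{e:source}, where $\phi\in L^2(\gamma_+)$ is its jump on $\gamma_+$.

The difference $f-\cS\phi-GK\cS\phi$ lies in $L^2H+L^4H$ and solves the homogeneous equation on $\R^2$. Since $R(\xi)$ is smooth for $\xi\ne0$, its Fourier transform is supported at the origin. So the difference is a polynomial in $x$, and hence zero. The condition $\cB f=0$ now reads $\bM_\lambda(\phi,J_\lambda m(\phi))=0$. Therefore $\phi=0$ and $f=0$.
\end{proof}

\begin{Proposition}\label{p:nonlinear}
There is $\delta_0>0$ such that, for small $\lambda>0$, problem \eqref{e:f} has exactly one solution with $\|f\|_X\le\delta_0$. It satisfies
\[
\|f\|_X\le C\ell^{-1},\qquad \|\Gamma(f,f)\|_Y\le C\ell^{-2},\qquad \|f\|_{L^\infty_3}\le C\lambda .
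\]
\end{Proposition}

\begin{proof}
Let $\Phi(f)$ solve \eqref{e:lin} with $g=\Gamma(f,f)$ and $r=r_*$. By Proposition \ref{p:linear}, the solutions of \eqref{e:f} in $X$ are exactly the fixed points of $\Phi$. From \eqref{e:data}, \eqref{e:bilinear} and \eqref{e:est3},
\[
\|\Phi(f)\|_X\le C(\ell^{-1}+\|f\|_X^2),\qquad \|\Phi(f)-\Phi(\tilde f)\|_X\le C(\|f\|_X+\|\tilde f\|_X)\|f-\tilde f\|_X .
\]
Choose $\delta_0$ small and then $\lambda$ small. Then $\Phi$ is a contraction of the closed ball of radius $\delta_0$, and its fixed point satisfies $\|f\|_X\le C/\ell$. The other two bounds follow from \eqref{e:bilinear} and \eqref{e:est1}.
\end{proof}

It remains to check that this solution is nonnegative and has the correct limit.

\begin{Lemma}\label{l:positive}
The function $F=M+\sqrt Mf$ is nonnegative.
\end{Lemma}

\begin{proof}
Write $F=F_+-F_-$ and $\varphi=F_-/\sqrt M$. Then $0\le\varphi\le|f|$. Since $|f|\le C\lambda$, the function $\varphi$ vanishes for $|v|\le V$, where $V\to\infty$ as $\lambda\to0$.

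The equation has the form $v\cdot\nabla F+\nu_FF=Q^+(F,F)$, with $\nu_F\ge\nu/2$ for small $\lambda$. The integral in \eqref{e:bc} is $(2\pi)^{-1/2}+\rmO(\lambda)$, so $F>0$ on $\gamma_+$. Moreover $Q^+(F,F)\ge-2Q^+(F_+,F_-)$ and $F_+\le M+\sqrt M|f|$. By (K1) and (K3),
\[
M^{-1/2}Q^+(F,F)\ge-K^+\varphi-2\Gamma^+(|f|,\varphi)\ge-C\big(\jv^{-4}+\lambda\jv^{-2}\big)\|\varphi\|_{L^\infty_3}.
\]
We integrate along the backward ray, up to the wall or to infinity, and find
\[
\jv^3\varphi\le C(\jv^{-2}+\lambda)\|\varphi\|_{L^\infty_3}.
\]
Hence $\|\varphi\|_{L^\infty_3}\le C(V^{-2}+\lambda)\|\varphi\|_{L^\infty_3}$. For small $\lambda$ this forces $\varphi=0$.
\end{proof}

\begin{Lemma}\label{l:decay}
The quantity $[f]=\lim_{R\to\infty}\|1_{|x|>R}f\|_{L^\infty_3}$ is zero.
\end{Lemma}

\begin{proof}
Extend $f$ to $\R^2$ by \eqref{e:ansatz}, with $g=1_\Omega\Gamma(f,f)$. Then $|f|\le f_0+\cA|f|$, where $f_0=|\cS\phi|+T^{-1}|g|$. The source $\phi=r_*-\cB T^{-1}(Kf+g)$ lies in $L^\infty_3$.

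Since $\nu\ge c|v|$, the damping factor over a distance $t$ is at most $\rme^{-ct}$, uniformly in $v$. Hence $[\cS\phi]=0$, and $[T^{-1}h]=0$ if $h\in L^\infty_2$ has bounded support in $x$. It follows that $[\cA h]\le C[h]$ for $h\in L^\infty_3$, and that $[f_0]\le C[f]^2$.

Iteration gives $|f|\le f_0+\cA f_0+\cA^2f_0+\cA^3|f|$. By Lemma \ref{l:sup}(1), for every $R$,
\[
[\cA^3|f|]=[\cA^3(1_{|x|>R}|f|)]\le C\|1_{|x|>R}f\|_{L^4H},
\]
and the right side tends to zero as $R\to\infty$. Thus $[f]\le C[f]^2$. Since $[f]\le C\lambda$, we conclude that $[f]=0$.
\end{proof}

\subsection{Matching and proof of the main theorem}\label{s:match}

\begin{proof}[Proof of Theorem \ref{t:main}]
Existence, uniqueness and part (1) follow from Proposition \ref{p:nonlinear} and Lemmas \ref{l:positive} and \ref{l:decay}. Let $(\phi,\Theta)$ be given by \eqref{e:ansatz}, with $g=1_\Omega\Gamma(f,f)$ and $r=r_*$.

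We first show that $m(\phi)$ is the vector $m$ of the theorem. The function $U=f-\cS\phi$ solves the homogeneous equation in $\Ob$, so the flux of $\langle vU,\psi_j\rangle$ through $\partial\Omega$ vanishes. On the side of the gas we therefore have
\[
\int_{\partial\Omega}\langle(v\cdot n)f,\psi_j\rangle\,dS=m_j(\phi).
\]
Condition \eqref{e:bc} gives $\int(v\cdot n)F\,dv=0$. The constant state $M$ contributes no flux through a closed curve. Since $\frac12|v|^2$ differs from $\frac12(|\zeta|^2-5)+\lambda\zeta_1$ by a constant, we obtain
\[
D_j=-m_j(\phi)\quad(j=1,2,3),\qquad q=\sqrt{5/2}\,m_4(\phi)+\lambda m_1(\phi).
\]
Thus $m=m(\phi)$. Part (3) now follows from \eqref{e:est2}, because $\|g\|_Y\le C\ell^{-2}$ and $\cN\le C\lambda$.

To prove part (2), note that \eqref{e:data} and \eqref{e:BG} give
\begin{equation}\label{e:match}
\bM_\lambda(\phi,\Theta-\Theta^0)=\big(\rmO(\lambda\ell^{-3/2}),\ J_\lambda^{-1}\Theta^0\big).
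\end{equation}
By Proposition \ref{p:border}, $\|\phi\|_{L^2(\gamma_+)}+|\Theta-\Theta^0|\le C\lambda/\ell$. In particular $|m|\le C\lambda/\ell$. Since $\bM_\lambda\to\bM_0$, we may replace $\bM_\lambda$ by $\bM_0$ in \eqref{e:match} at the cost of an error $\rmo(\lambda/\ell)$. Also $J_\lambda^{-1}\Theta^0=m+\rmO(\lambda\ell^{-2})$. Hence
\[
\bM_0(\phi,\Theta-\Theta^0)=(0,m)+\rmo(\lambda/\ell).
\]
Define the matrix $J''$ by letting $J''y$ be the second component of $\bM_0^{-1}(0,y)$, for $y\in\R^4$. The inner problem then gives
\[
\Theta=\Theta^0+J''m+\rmo(\lambda/\ell).
\]
The outer problem gives $\Theta=J_\lambda m=(\ell J+J'+\rmO(\lambda))m$. Equating the two, with $\Lambda=J'-J''$, we find
\[
(\ell J+\Lambda)m=\Theta^0+\rmo(\lambda/\ell).
\]
This is \eqref{e:law}. Its leading term gives the formulas for $D$ and $q$.
\end{proof}

\section{Discussion}\label{s:discuss}

We have extended the existence theory of Ukai and Asano \cite{UA} to the plane, and the theory of Finn and Smith \cite{FS} to a kinetic equation. The leading terms of the drag and of the heat transfer do not depend on the obstacle, even when it is much smaller than the mean free path, provided that $\lambda$ is small enough. The reason is visible in \eqref{e:split}. The logarithm is accumulated over the scales between the obstacle and $1/\lambda$, and on almost all of these the gas behaves as a continuum.

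In some respects more is known in three dimensions or for viscous fluids, and this suggests the following questions, which we do not settle.
\begin{enumerate}
\item Our uniqueness statement holds in a ball of $X$. For incompressible flow at small Reynolds number, uniqueness holds among all solutions with finite Dirichlet integral \cite{KR}. The kinetic analogue would concern solutions with finite entropy production.
\item Our constants depend on the size of $\Ob$. Bounds that are uniform in the Knudsen number would give the plane version of the hydrodynamic limit in \cite{EGM}.
\item We describe the wake in the norm $\|\cdot\|_*$. We do not prove a pointwise rate of decay, and we do not study stability in time.
\item We use convexity to ensure that a molecule leaving the wall cannot return to it without a collision. A general obstacle adds wall-to-wall terms to the operator $\bM_\lambda$.
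\end{enumerate}

\appendix

\section{Proofs of subsidiary results}\label{s:app}

\subsection{Traces and compactness}

\begin{proof}[Proof of Lemma \ref{l:transport}]
For fixed $v$ with $\bar v\ne0$, each line in the direction $\bar v$ meets each of $\gamma_\pm$ at most once. The change of variables $(x,s)\mapsto x+s\bar v$, with $x\in\partial\Omega$, has Jacobian $|v\cdot n|$.

(1) Let $\chi\in C_c^\infty(B)$ equal $1$ near $\overline\Ob$. The function $U$ is absolutely continuous along almost every line, and on $\gamma_\pm$ we have
\[
|U(x,v)|^2\le\int_\R\big|\partial_s|\chi U|^2(x+s\bar v,v)\big|\,ds .
\]
Integration over $\gamma_\pm$ bounds $\|U\|^2_{L^2(\gamma_\pm)}$ by $C\int_B(\|U\|_H^2+\|U\|_H\|v\cdot\nabla U\|_{H'})dx$. Integration along lines also proves Green's formula in $\Ob$ and in $\Omega$ for the functions to which we applied it.

(2) The change of variables gives, for $p\ge1$,
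\begin{equation}\label{e:Sp}
\int|\cS\phi(x,v)|^pdx=\frac1{p\nu}\int_{\partial\Omega}|\phi|^p(v\cdot n)_+dS .
\end{equation}
Since $|v|\le C\nu$, the same computation shows that $\cS$ is bounded into $L^2(\rme^{4a|x|}dx;H)$ for small $a$. It converges in this operator norm because
\[
|\rme^{-\nu_\lambda s}-\rme^{-\nu_0s}|\le C\lambda s\,\rme^{-c\jv s}.
\]

Compactness follows from velocity averaging \cite{GLPS}, and we include the argument. The operator $K$ is a norm limit of operators of finite rank built from bounded functions with compact support. Let $\vartheta(v)$ be such a function. By the exponential decay and Rellich's theorem, it suffices to bound $\langle\cS\phi,\vartheta\rangle$ in the Sobolev space $W^{1/16,2}(\R^2)$.

Let $\mu=\phi\,(v\cdot n)_+\delta_{\partial\Omega}$. By the trace theorem for Lipschitz curves, $\mu$ is bounded in $L^2(\operatorname{supp}\vartheta;W^{-3/4,2}(\R^2))$ by $C\|\phi\|_{L^2(\gamma_+)}$. We have $\widehat{\cS\phi}=\hat\mu/(\nu+\rmi v\cdot\xi)$. For $|\xi|\ge1$, the part of $\operatorname{supp}\vartheta$ on which $|v\cdot\xi|\le|\xi|^{7/8}$ has measure at most $C|\xi|^{-1/8}$. Splitting the integral over $v$ accordingly gives
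\[
|\langle\widehat{\cS\phi},\vartheta\rangle|\le C|\xi|^{-1/16}\|\widehat{\cS\phi}\|_{L^2_v}+C|\xi|^{-7/8}\|\hat\mu\|_{L^2(\operatorname{supp}\vartheta)} .
\]
This is the required bound. The constants in this step may depend on $\vartheta$.

(3) By convexity the problem is equivalent to $f=f_b+1_\Ob T^{-1}1_\Ob Kf$. Here $f_b\in L^2(\Ob;H)$ is the damped free transport of the data. The averaging argument, with $\mu\in L^2$, shows that $1_\Ob KT^{-1}1_\Ob$ is compact on $L^2_{x,v}$. So $1_\Ob T^{-1}1_\Ob K$ has a compact square, and the Fredholm alternative applies.

If the data vanish, Green's formula gives $Lf=0$. Then $v\cdot\nabla f=0$, and so $f=0$. Hence the problem is solvable for all data. The solution lies in $L^2(\Ob;H)$ by the mapping property of $T^{-1}$, and Green's formula bounds its trace on $\gamma_+$.
\end{proof}

\subsection{Pointwise bounds}

\begin{proof}[Proof of Lemma \ref{l:sup}]
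Let
\[
Z_1=L^4_xL^2_v+L^\infty_1,\qquad Z_2=L^\infty_xL^4_v,\qquad Z_3=L^\infty_1,\qquad Z_4=L^\infty_3 .
\]
All the spaces $Z_0,\dots,Z_4$ are lattices that contain $L^\infty_3$, and $L^\infty_1\subset Z_2$. We claim that $\cA$ is bounded from $Z_j$ to $Z_{j+1}$ for $j=0,\dots,3$.

Let $h\ge0$, and put $u(x)=\sup_v|K|h(x,v)$. By (K1), $u(x)\le C\|h(x)\|_{L^p_v}$ for $2\le p\le\infty$. We have $\cA h=\int_0^\infty h_s\,ds$, where $h_s(x,v)=\rme^{-\nu s}|K|h(x-s\bar v,v)$. Using $\nu\ge c(1+|v_3|)$ and integrating first in $v_3$ and then in $\bar v$, we get
\[
\|h_s\|_{L^\infty_xL^p_v}\le C\rme^{-cs}s^{-3/p}\|u\|_{L^p},\qquad p=2,4 .
\]
The case $p=4$ shows that $\cA$ maps $L^4_xL^2_v$ to $Z_2$. We also have $\|h_s\|_{L^2_{x,v}}\le C\rme^{-cs}\|h\|_{L^2_{x,v}}$. Combined with the case $p=2$, this gives
\[
\|h_s\|_{L^4_xL^2_v}\le C\rme^{-cs}s^{-3/4}\|h\|_{L^2_{x,v}} .
\]
So $\cA$ maps $L^2_{x,v}$ to $L^4_xL^2_v$. Finally, by (K1), $\cA$ maps $L^\infty_xL^p_v$ to $L^\infty_1$ for $p=2,4$, and it maps $L^\infty_1$ to $L^\infty_3$. This proves the claim and part (1).

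For part (2) let $U=T^{-1}(Kf+g)$. The boundary condition says that
\[
\phi=r-U|_{\gamma_+}+M_wM^{-1/2}z,\qquad z(x)=\int_{v\cdot n<0}U\sqrt M\,|v\cdot n|\,dv .
\]
On a ray that leaves the wall, the term $-U|_{\gamma_+}$ cancels the part of the integral $T^{-1}(Kf+g)$ that lies behind the starting point. Therefore, almost everywhere in $\R^2\times\R^3$,
\begin{equation}\label{e:iterate}
|f|\le f_0+\cA|f|+\cW|f|,\qquad \|f_0\|_{L^\infty_3}\le C\big(\|r\|_{L^\infty_3}+\|g\|_{L^\infty_2}\big),
\end{equation}
where
\[
\cW h=\cS(M_wM^{-1/2}z_h),\qquad z_h(x)=\int(\cA h)(x,v)\sqrt M\,|v\cdot n|\,dv .
\]
We show that $\cW$ also maps $Z_j$ to $Z_{j+1}$. Polar coordinates in $\bar v$ and the substitution $t=s|\bar v|$ give
\[
z_h(x)\le C\int_{\R^2}\frac{\rme^{-c|x-y|}}{|x-y|}\,u(y)\,dy .
\]
If $u\in L^4+L^\infty$, then $z_h$ is bounded. Since $M_wM^{-1/2}$ has Gaussian decay, we get $\cW h\in L^\infty_3$. This covers $h\in Z_1,Z_2,Z_3$ and $h\in L^\infty_xL^2_v$.

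If $h\in L^2_{x,v}$, then $u\in L^2$. The function $\rme^{-c|y|}|y|^{-7/8}$ lies in $L^2(\R^2)$, so H\"older's inequality with exponents $4,4,2$ gives
\[
z_h(x)^4\le C\|u\|_{L^2}^2\int u(y)^2|x-y|^{-1/2}dy .
\]
Integrating over $\partial\Omega$, we find $\|z_h\|_{L^4(\partial\Omega)}\le C\|u\|_{L^2}$. By \eqref{e:Sp} and Minkowski's inequality, $\cW h\in L^2_vL^4_x\subset L^4_xL^2_v$.

Inequality \eqref{e:iterate} now yields $\|f\|_{Z_{j+1}}\le C(\|f_0\|_{L^\infty_3}+\|f\|_{Z_j})$ for $j=0,\dots,3$. This proves part (2).
\end{proof}

\begin{thebibliography}{GLPS88}

\bibitem[Cer68]{Cer} C. Cercignani, \emph{Stokes paradox in kinetic theory}, Phys. Fluids \textbf{11} (1968), 303--308.

\bibitem[CIP94]{CIP} C. Cercignani, R. Illner, and M. Pulvirenti, \emph{The mathematical theory of dilute gases}, Springer, 1994.

\bibitem[EGM18]{EGM} R. Esposito, Y. Guo, and R. Marra, \emph{Hydrodynamic limit of a kinetic gas flow past an obstacle}, Comm. Math. Phys. \textbf{364} (2018), 765--823.

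\bibitem[EP75]{EP} R. S. Ellis and M. A. Pinsky, \emph{The first and second fluid approximations to the linearized Boltzmann equation}, J. Math. Pures Appl. \textbf{54} (1975), 125--156.

\bibitem[FS67]{FS} R. Finn and D. R. Smith, \emph{On the stationary solutions of the Navier--Stokes equations in two dimensions}, Arch. Rational Mech. Anal. \textbf{25} (1967), 26--39.

\bibitem[GKR21]{GKR} J. Guillod, M. Korobkov, and X. Ren, \emph{Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force}, arXiv:2111.11042.

\bibitem[GLPS88]{GLPS} F. Golse, P.-L. Lions, B. Perthame, and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

\bibitem[GNP97]{GNP} G. P. Galdi, A. Novotn\'y, and M. Padula, \emph{On the two-dimensional steady-state problem of a viscous gas in an exterior domain}, Pacific J. Math. \textbf{179} (1997), 65--100.

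\bibitem[GPS88]{GPS} F. Golse, B. Perthame, and C. Sulem, \emph{On a boundary layer problem for the nonlinear Boltzmann equation}, Arch. Rational Mech. Anal. \textbf{103} (1988), 81--96.

\bibitem[Gra63]{Grad} H. Grad, \emph{Asymptotic theory of the Boltzmann equation, II}, Rarefied Gas Dynamics, vol. I, Academic Press, 1963, pp. 26--59.

\bibitem[Guo10]{Guo} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 713--809.

\bibitem[JV17]{JV} G. Jaramillo and S. C. Venkataramani, \emph{Target patterns in a 2-d array of oscillators with nonlocal coupling}, arXiv:1706.00524.

\bibitem[KR21]{KR} M. Korobkov and X. Ren, \emph{Uniqueness of plane stationary Navier--Stokes flow past an obstacle}, Arch. Ration. Mech. Anal. \textbf{240} (2021), 1487--1519.

\bibitem[KY98]{KY} H. Kozono and M. Yamazaki, \emph{Exterior problem for the stationary Navier--Stokes equations in the Lorentz space}, Math. Ann. \textbf{310} (1998), 279--305.

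\bibitem[Lam11]{Lamb} H. Lamb, \emph{On the uniform motion of a sphere through a viscous fluid}, Phil. Mag. \textbf{21} (1911), 112--121.

\bibitem[Sim76]{Sim} B. Simon, \emph{The bound state of weakly coupled Schr\"odinger operators in one and two dimensions}, Ann. Physics \textbf{97} (1976), 279--288.

\bibitem[UA83]{UA} S. Ukai and K. Asano, \emph{Steady solutions of the Boltzmann equation for a gas flow past an obstacle, I. Existence}, Arch. Rational Mech. Anal. \textbf{84} (1983), 249--291.

\bibitem[UYZ09]{UYZ} S. Ukai, T. Yang, and H. Zhao, \emph{Stationary solutions to the exterior problems for the Boltzmann equation, I. Existence}, Discrete Contin. Dyn. Syst. \textbf{23} (2009), 495--520.

\bibitem[Vid70]{Vid} I. Vidav, \emph{Spectra of perturbed semigroups with applications to transport theory}, J. Math. Anal. Appl. \textbf{30} (1970), 264--279.

\bibitem[YS85]{YS} K. Yamamoto and K. Sera, \emph{Flow of a rarefied gas past a circular cylinder}, Phys. Fluids \textbf{28} (1985), 1286--1293.

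\end{thebibliography}

\end{document}
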